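\documentclass{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\Y}{\mathcal Y}
\newcommand{\eps}{\varepsilon}
\newcommand{\spt}{\operatorname{spt}}

\begin{document}
\title{Nonstationary limits of smooth Yang-Mills connections on spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
For every $n\ge5$ we construct a smooth metric on $S^n$ and, for this one metric, a sequence of smooth Yang-Mills connections of bounded energy on the trivial $SO(5)$-bundle whose weak limit is not stationary. The metric is $C^1$-close to the round metric and agrees with it outside a small ball. The blow-up locus is an $(n-4)$-dimensional spherical cap with nonempty boundary. Thus Tian's stationarity question has a negative answer on closed manifolds in every supercritical dimension. This strengthens a theorem of Han, Li and Wen on singular $SO(15)$-connections over $B^5$.
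\end{abstract}
\maketitle

\section{Introduction}

Let $(M^n,g)$ be a Riemannian manifold and let $A$ be a connection with compact structure group on a vector bundle over $M$. It is a Yang-Mills connection if it is critical for the energy $\frac12\int_M|F_A|^2dV_g$, that is, if
\[
\Y_g(A):=\delta^AF_A=0 .
\]
In an orthonormal frame, its stress tensor is
\[
T_A(e_i,e_j)=|F_A|^2\delta_{ij}-2\sum_k\langle F_A(e_i,e_k),F_A(e_j,e_k)\rangle .
\]
A weak solution is stationary if $\int_M\langle T_A,DX\rangle dV_g=0$ for all compactly supported smooth vector fields $X$. Smooth solutions have this property.

Consider smooth Yang-Mills connections $A_j$ of bounded energy on a closed manifold. Tian \cite{Tian} showed that along a subsequence $|F_{A_j}|^2dV_g$ converges to the energy measure of a limit connection plus an $(n-4)$-rectifiable defect measure. The density of the latter is a sum of energies of bubbles, by work of Rivi\`ere \cite{Riviere} and Naber and Valtorta \cite{NV}. The first variations of the limit connection and of the defect measure add up to zero, and the question is whether each vanishes; see \cite[Section 5]{Tian2}.

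For harmonic maps, Ding, Li and Li \cite{DLL} found stationary maps with a nonstationary weak limit, and Li and Wang \cite{LW} recently found a nonstationary tangent map. Han, Li and Wen \cite{HLW} constructed stationary $SO(15)$-connections on $B^5$ with a nonstationary limit. Their connections are cones, singular at the origin, and they leave the case of smooth sequences open.

In this paper, we treat smooth sequences on a closed manifold with a fixed metric. In this setting a degenerating sequence cannot be obtained by rescaling one solution or by varying boundary data. We prove the following.

\begin{theorem}\label{thm:main}
Let $n\ge5$, let $g_0$ be the round metric of $S^n$, and let $U\subset S^n$ be nonempty and open. Every $C^1$-neighborhood of $g_0$ contains a smooth metric $g$, equal to $g_0$ outside $U$, with the following property. On the trivial bundle $S^n\times\R^5$ over $(S^n,g)$, with structure group $SO(5)$, there are smooth Yang-Mills connections $A_j$, bounded in $W^{1,2}\cap L^4$, and a weak Yang-Mills connection $A_\infty$ such that
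\begin{gather*}
A_j\to A_\infty\text{ in }L^2,\qquad A_j\rightharpoonup A_\infty\text{ in }W^{1,2},\qquad F_{A_j}\rightharpoonup F_{A_\infty}\text{ in }L^2,\\
|F_{A_j}|^2dV_g\rightharpoonup|F_{A_\infty}|^2dV_g+32\pi^2\,\mathcal H^{n-4}\lfloor\Gamma .
\end{gather*}
Here $\Gamma$ is a closed geodesic ball, of radius between $\pi/4$ and $3\pi/4$, in a great sphere $S^{n-4}$. Up to gauge, $A_\infty$ is smooth outside $\partial\Gamma$. If $\mathbf n$ is the outer conormal of $\partial\Gamma$, then
\begin{equation}\label{eq:force}
\int_{S^n}\langle T_{A_\infty},DX\rangle dV_g=-32\pi^2\int_{\partial\Gamma}g(X,\mathbf n)\,d\mathcal H^{n-5}
\end{equation}
for every smooth vector field $X$. In particular, neither $A_\infty$ nor $\Gamma$ is stationary.
\end{theorem}

The range of dimensions is optimal, since for $n\le4$ the limit is smooth \cite{Uhlenbeck}. As the bundle is trivial, the theorem extends, with a different constant in place of $32\pi^2$, to every compact group whose Lie algebra contains $\so(5)$. This covers all compact simple groups except those locally isomorphic to $SU(2)$, $SU(3)$ or $G_2$. We do not settle these three cases, nor the case $g=g_0$.

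The construction starts from smooth equivariant Yang-Mills connections $a_j$ on the round sphere which converge to a connection with conical singularities along a great sphere $S^{n-5}$. They come from an oscillating ordinary differential equation. This mechanism is known for harmonic maps \cite{BC,CW}, and infinite equivariant families of Yang-Mills connections on spheres were found by Gastel \cite{Gastel}. We then glue a bubble of variable size $\lambda$ onto $a_j$ along a great sphere $\Sigma=S^{n-4}$ with equator $S^{n-5}$. For a suitable orientation of the bubble, $\lambda$ approximately satisfies
\[
-\Delta\lambda+(k-n+4)\lambda=\sigma\chi\quad\text{on }\Sigma .
\]
The source $\sigma\chi$ is produced by changing the metric near the north pole of $\Sigma$. The potential $k$ is produced by the curvature of $a_j$, and as $j\to\infty$ it becomes an inverse square barrier along the equator. Hence $\lambda$ stays positive on the northern hemisphere and tends to zero on the southern one.

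The reduction to an equation on $\Sigma$ follows Brendle \cite{Brendle}, and the splitting into an inner and an outer problem follows del Pino, Kowalczyk and Wei \cite{dPKW}. We prove the estimates that we need, since they must be uniform as the background degenerates and as $\max\lambda/\min\lambda\to\infty$.

\section{Preliminaries}

As in \cite{HLW}, we use $\langle\xi,\xi'\rangle=\operatorname{Tr}(\xi^T\xi')$ and $|F|^2=\sum_{i<j}|F(e_i,e_j)|^2$. For $X,Y\in\R^5$ we write $X\wedge Y=XY^T-YX^T\in\so(5)$. The linearization of $\Y_g$ and its elliptic version are
\[
H_A=\delta^Ad^A+R_A,\qquad L_A=H_A+d^A\delta^A=\nabla^*\nabla+\operatorname{Ric}+2R_A,\qquad (R_Av)_i=\sum_k[F_A(e_k,e_i),v_k].
\]
If $A$ is Yang-Mills, then $H_Ad^A=0$ and $\delta^AH_A=0$. We fix a smooth nondecreasing function $\eta$ with $\eta(t)=0$ for $t\le1$ and $\eta(t)=1$ for $t\ge2$.

The group $O(5)$ acts on $\so(5)$-valued forms by rotating the base and conjugating the values. We denote the average over this action by $\Pi$. Let $K\subset O(4)\subset O(5)$ be generated by $O(2)\times O(2)$ and the exchange of the two planes. It contains the first four coordinate reflections and permutes $e_1,\dots,e_4$ transitively. It follows that
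\begin{equation}\label{eq:K}
\begin{gathered}
(\R^5)^K=\R e_5,\qquad \so(5)^K=0,\qquad(\R^5\otimes\so(5))^K=\R\sum_{i\le4}e_i\otimes(e_i\wedge e_5),\\
(\R^5\otimes\R^5)^K=\R I\oplus\R\operatorname{diag}(1,1,1,1,-4),
\end{gathered}
\end{equation}
and that these four representations have no $K$-fixed vectors after twisting by the determinant.

Let $p$ be the position vector of $S^4$ and set $a=p\wedge dp$. This is the Yang-Mills connection used in \cite{HLW}. It is the Levi-Civita connection of $\R^5=TS^4\oplus\R p$, so $F_a(X,Y)=X\wedge Y$ and $\int_{S^4}|F_a|^2=32\pi^2$. The splitting $\so(5)=\Lambda^2TS^4\oplus(p\wedge TS^4)$ is parallel, and there are no nonzero parallel sections. We call the two summands even and odd. Put $\omega=i_{e_5^T}F_a$, where $e^T$ is the part of $e\in\R^5$ tangent to $S^4$.

\begin{lemma}\label{lem:S4}
We have $\delta^a\omega=0$ and $H_a\omega=0$. Let $b$ be an $\so(5)$-valued $1$-form on $S^4$ whose even part is $K$-invariant and whose odd part is $L^2$-orthogonal to the form $a$. Then $\int\langle H_ab,b\rangle\ge0$, with equality only if $b=\kappa\omega+d^a\xi$ for some $\kappa\in\R$ and some section $\xi$.
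\end{lemma}

\begin{proof}
The operator $H_a$ preserves parity, and we may assume $\delta^ab=0$. An odd form is $b(X)=p\wedge hX$ with $h\in\operatorname{End}TS^4$, and $R_a$ sends $h$ to $h^T-(\operatorname{tr}h)I$. On the scalar, skew and trace-free symmetric parts of $h$, the operator $L_a$ is therefore $\nabla^*\nabla-3$, $\nabla^*\nabla+1$ and $\nabla^*\nabla+5$. The first positive eigenvalue of $S^4$ is $4$, so $L_a\ge1$ on odd forms orthogonal to $a$.

On $\Lambda^\pm TS^4$ the connection $a$ is an instanton of charge $\pm1$. Its Hessian is nonnegative, and the coclosed null space has dimension five and consists of the conformal deformations $i_{e^T}F_a^\pm$ \cite{AHS}. The $O(5)$-representation on the sum of the two null spaces is $\R^5\oplus(\R^5\otimes\det)$. By \eqref{eq:K}, its $K$-fixed part is $\R\omega$.
\end{proof}

\section{Equivariant Yang-Mills connections and their perturbations}

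In this section, we construct the connections $a_j$ and solve the inhomogeneous Yang-Mills equation near them, uniformly in $j$.

Set $l=n-4$ and write $S^n=\{(y,y')\in\R^5\times\R^l:|y|^2+|y'|^2=1\}$. Let $|y|=\sin r$ with $0\le r\le\pi/2$, let $p=y/|y|$, and let $S_0=\{y=0\}$. An object on $S^n$ is called symmetric if it is invariant under $K\times O(l)$, where $O(l)$ acts only on $y'$. We keep the names $a$ and $\omega$ for the pullbacks by $p$ to $S^n\setminus S_0$ and to $\R^5\setminus\{0\}$. On $\R^5$ we put $r=|y|$.

The $O(5)\times O(l)$-invariant connections are the forms $(1-w(r))a$. Their curvature is $(1-w^2)F_a-w'dr\wedge a$, and
\begin{equation}\label{eq:ode}
\Y_{g_0}((1-w)a)=\frac{\mathcal Dw+3w(1-w^2)}{\sin^2r}\,a,\qquad\mathcal Dw=\frac{(\sin^2r\cos^{l-1}r\,w')'}{\cos^{l-1}r}.
\end{equation}
On $\R^5$ the corresponding equation is $(r^2W')'+3W(1-W^2)=0$. The substitution $w=1-r^2f$ turns both into regular radial equations in seven variables. So there are unique smooth even solutions $W=1-r^2+O(r^4)$ and $w_\eps=1-r^2/\eps^2+O(r^4)$, and they depend smoothly on $\eps$. The function $\phi_\eps=-\eps\partial_\eps w_\eps$ solves
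\begin{equation}\label{eq:linode}
\mathcal D\phi+3(1-3w_\eps^2)\phi=0 .
\end{equation}
As $\eps\to0$, we have $w_\eps(\eps r)\to W$ and $\phi_\eps(\eps r)\to rW'$ locally smoothly. We set
\[
a_W=(1-W)a,\qquad\rho=(\eps^2+\sin^2r)^{1/2}.
\]

\begin{lemma}\label{lem:ode}
For $r>0$ we have $|W|<1$ and $|rW'|\le1-W^2$. There is a sequence $\eps=\eps_j\to0$ such that $w_j=w_{\eps_j}$ defines a smooth Yang-Mills connection $a_j=(1-w_j)a$ on $(S^n,g_0)$, and
\begin{equation}\label{eq:wbound}
|w_j^{(i)}|\le C_i\eps^{1/2}\rho^{-1/2-i}\qquad(i\ge0).
\end{equation}
If $\tilde\phi_\eps$ is the solution of \eqref{eq:linode} which is regular at $\pi/2$ and equals $w_j$ there, then the constant
\[
\mathcal W(\tilde\phi_\eps,\phi_\eps):=\sin^2r\cos^{l-1}r\,(\tilde\phi_\eps\phi_\eps'-\tilde\phi_\eps'\phi_\eps)
\]
has absolute value at least $\eps/C$.
\end{lemma}

\begin{proof}
Let $t=\log\tan(r/2)$ and $\varpi=\sin r\cos^{l-1}r$. Fix $r_0<\pi/2$ such that $\varpi$ increases on $(0,r_0]$. The equation is $\varpi^{-1}(\varpi w_t)_t+3w(1-w^2)=0$, so $w_t^2-\frac32(1-w^2)^2$ decreases from $0$ on this interval. The same holds for $W$ on $(0,\infty)$, with $t=\log r$ and $\varpi=e^t$. Hence $|W|<1$, and $(W,W_t)\to0$ by LaSalle's principle. The functions $f_\pm=1-W^2\pm W_t$ satisfy
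\[
(f_\pm)_t=-(1\pm2W)f_\pm+(1-W^2)(1\mp W).
\]
Near $t=-\infty$, $f_+$ is bounded and $f_-$ is positive. Thus both are positive everywhere.

For large $\Lambda$ and small $\eps$, the pair $(w_\eps,\partial_tw_\eps)$ is small at $r=\Lambda\eps$, and by monotonicity it stays small up to $r_0$. The function $u=(\varpi/\eps)^{1/2}w_\eps$ satisfies
\begin{equation}\label{eq:osc}
u_{tt}+\big(\tfrac{11}4+O(r^2)-3w_\eps^2\big)u=0\qquad(\eps\le r\le r_0).
\end{equation}
Gronwall's inequality gives $|u|\le C(r/\eps)^{1/4}$, and so $\int w_\eps^2dt\le C$ on this interval. A second application gives $C^{-1}\le|u|+|u_t|\le C$. The same transformation turns \eqref{eq:linode} into \eqref{eq:osc} with $9w_\eps^2$ in place of $3w_\eps^2$, and the fundamental matrix of this equation is likewise uniformly bounded.

As $\eps\to0$, the number of zeros of $u$ tends to infinity. So the point $(w_\eps,\partial_tw_\eps)(r_0)$ spirals infinitely often into the origin. The data at $r_0$ of the small solutions that are regular at $\pi/2$ form a regular $C^1$ curve through the origin. The spiral meets this curve at parameters $\eps_j\to0$. This gives $a_j$ and \eqref{eq:wbound}.

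On $[r_0,\pi/2]$ we have $\tilde\phi_\eps=w_j+O(\eps^{3/2})$ in $C^1$. Also $\mathcal W(w_j,\phi_\eps)'=6w_j^3\phi_\eps\cos^{l-1}r$. By dominated convergence,
\[
\eps^{-1}\mathcal W(\tilde\phi_\eps,\phi_\eps)\to6\int_0^\infty W^3rW'\,dr=-\frac32\int_0^\infty W^4dr\ne0.\qedhere
\]
\end{proof}

We next determine the kernels of the limits of $L_{a_j}$. In Cartesian components on $\R^5$, write
\[
L_a=-\partial_r^2-4r^{-1}\partial_r+r^{-2}(\mathcal A-2),
\]
where $\mathcal A$ is a self-adjoint elliptic operator on $S^4$. We fix $\beta\in(0,\frac14)$ such that $\beta(\beta+1)$ is not an eigenvalue of $\mathcal A$.

\begin{lemma}\label{lem:soliton}
Let $v$ be a $K$-invariant $1$-form on $\R^5$ with $L_{a_W}v=0$, $\Pi v=0$ and $|v|\le C(1+r)^{\beta-1}$. Then $v$ is a multiple of $i_{e_5}F_{a_W}$.
\end{lemma}

\begin{proof}
We treat separately the $O(5)$-isotypic component of the standard representation $\R^5$ and its orthogonal complement.

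\emph{Case 1: $v$ lies in the complement.} Write $L_{a_W}=-\partial_r^2-4r^{-1}\partial_r+r^{-2}(P+2\mathcal R)$. Here $\mathcal R=r^2R_{a_W}$, and $P$ is the connection Laplacian of $a-W(r)a$ on $S^4$, acting on each Cartesian component. We claim that, in $L^2(S^4)$,
\begin{equation}\label{eq:angular}
\langle(P+2\mathcal R)v,v\rangle\ge-\tfrac32\|v\|^2\quad\text{for every }r .
\end{equation}

When $W=0$, the operator $P$ is the rough Laplacian on vector fields and $2$-forms. Its eigenvalues are $1,7,15,\dots$ on gradients, $3,9,\dots$ on divergence-free fields, and $2,8,\dots$ on $2$-forms \cite{IT}. Group the eigenspaces according to the eigenvalues $\{1\}$, $\{2,3\}$, $\{7\}$ and $[8,\infty)$. Each group is a sum of $SO(5)$-isotypic components, so $P$ preserves it for every $W$. The first group is $\{p\wedge e:e\in\R^5\}$. The second consists of copies of $\Lambda^2\R^5$, possibly twisted by the determinant. By \eqref{eq:K} and our assumptions, $v$ has no component in the second group, and
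\[
v=v_0+v_1,\qquad v_0(Y)=p\wedge hY,
\]
where $h=h(r)$ is a trace-free symmetric matrix and the components of $v_1$ lie in the last two groups.

The map $\xi\mapsto[a,\xi]$ reverses parity, and $|[a,\xi]|^2$ equals $3|\xi|^2$ for odd $\xi$ and $2|\xi|^2$ for even $\xi$. Thus $P=1+3W^2$ on the first group, $P=7+3W^2$ on the third, and $P\ge(\sqrt8-\sqrt3|W|)^2$ on the fourth. Put $k_0=1-W^2$. Since $1-2\sqrt{24}|W|+10W^2\ge-\frac75$, we get
\[
\langle(P-7k_0)v_1,v_1\rangle\ge-\tfrac32\|v_1\|^2 .
\]

For the curvature $F(X,Y)=X\wedge Y$ on $\R^5$, the operator $R$ has eigenvalues $-3,-2,1$ on the vector, totally skew and remaining parts of $\R^5\otimes\so(5)$. Since $|rW'|\le k_0$, the tensor $r^2F_{a_W}/k_0$ is a convex combination of this curvature and its conjugate by $I-2pp^T$. Hence $0\le k_0-\mathcal R\le4k_0$. From the formula for $R_a$ in the proof of Lemma \ref{lem:S4},
\[
|v_0|^2=2(|h|^2-|hp|^2),\qquad\langle\mathcal Rv_0,v_0\rangle=2k_0(|h|^2-2|hp|^2)
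\]
pointwise. The mean of $|hp|^2$ is $|h|^2/5$, so $\langle(k_0-\mathcal R)v_0,v_0\rangle=\frac14k_0\|v_0\|^2$ in $L^2$. By the triangle inequality,
\[
\langle(k_0-\mathcal R)v,v\rangle\le k_0\big(\tfrac12\|v_0\|+2\|v_1\|\big)^2\le k_0\big(\tfrac94\|v_0\|^2+\tfrac92\|v_1\|^2\big).
\]
Thus $2\langle\mathcal Rv,v\rangle\ge-\frac52k_0\|v_0\|^2-7k_0\|v_1\|^2$, and \eqref{eq:angular} follows.

Where $f(r)=\|v(r\,\cdot)\|$ is positive, it therefore satisfies $f''+4r^{-1}f'+\frac32r^{-2}f\ge0$. The function $r^{-3/4}$ satisfies the opposite strict inequality, so $r^{3/4}f$ has no positive maximum. It tends to zero at $0$ and at $\infty$. Hence $v=0$.

\emph{Case 2: $v$ lies in the standard component.} The section $\delta^{a_W}v$ is harmonic and tends to zero at infinity. So it vanishes, and $H_{a_W}v=0$. Subtract $d^{a_W}\int_0^rv(\partial_r)dr$ from $v$ to remove its radial part. With $t=\log r$, the result is a family $b(t)$ of $1$-forms on $S^4$ such that
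\begin{equation}\label{eq:radial}
b_{tt}+b_t=H_{(1-W)a}\,b,
\end{equation}
and $(b,b_t)\to0$ as $t\to-\infty$. By Frobenius reciprocity, the standard representation occurs twice in the $\so(5)$-valued $1$-forms on $S^4$ and once in the sections. Thus the $K$-invariant solutions of \eqref{eq:radial} in this component form a space of dimension four. It carries the symplectic form $e^t(\langle b,\tilde b_t\rangle-\langle b_t,\tilde b\rangle)$. The solutions with $(b,b_t)$ bounded at $-\infty$ form an isotropic subspace, of dimension at most two. One of them is $d^{a_W}(p\wedge e_5)$, which does not tend to zero. So those that tend to zero form a space of dimension at most one.

The form $i_{e_5}F_{a_W}$ satisfies the assumptions on $v$. It is not an infinitesimal gauge transformation, since $|F_{a_W}|$ is not translation invariant. Consequently
\[
v=\kappa\,i_{e_5}F_{a_W}+d^{a_W}\xi,\qquad\xi=f(r)\,p\wedge e_5 ,
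\]
with $\xi$ smooth and harmonic. This means $f''+4r^{-1}f'=(1+3W^2)r^{-2}f$, for which $r^{1/4}$ is a strict supersolution. We have $f=O(r)$ at $0$, and the bound on $v$ gives $f=O(r^\beta)$ at infinity. As in Case 1, $f=0$.
\end{proof}

Let $\Sigma=\{y_1=\dots=y_4=0\}\cong S^l$, with latitude $z\in[-\frac\pi2,\frac\pi2]$ defined by $y_5=\sin z$. Its equator is $S_0$. We parametrize a neighborhood of $\Sigma$ by $(x,q)\mapsto(\Omega x,N_0q)$, where $x\in\R^4$, $|x|<2$ and $q\in\Sigma$. Then
\[
g_0=\Omega^2|dx|^2+N_0^2g_\Sigma,\qquad\Omega=\frac1{1+|x|^2/4},\qquad N_0=\frac{1-|x|^2/4}{1+|x|^2/4}.
\]
Let $\Phi_\tau$ be the flow of the symmetric vector field $Z=(1-\eta(4|z|))(1-\eta(2|x|))\partial_z$. We will use it to move $S_0$ along $\Sigma$.

\begin{lemma}\label{lem:cone}
Let $\gamma\in\{\beta,\beta-\frac12\}$, and let $v$ be a $1$-form with $\Pi v=0$ and $|v|\le Cr^{\gamma-1}$.
\begin{enumerate}
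\item[(i)] If $v$ is $K$-invariant and $L_av=0$ on $\R^5\setminus\{0\}$, then $v=0$.
\item[(ii)] If $v$ is symmetric and $L_av=0$ on $S^n\setminus S_0$, then $v\in\R\omega$.
\item[(iii)] If $v$ is symmetric, $\gamma=\beta$ and $L_av=\tau H_a(i_ZF_a)$ on $S^n\setminus S_0$, then $\tau=0$ and $v=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) If $v$ has tangential part $b$ and radial part $\varphi$ on $S^4$, the Gauss formula gives
\[
\int_{S^4}\langle\mathcal Av,v\rangle=\int_{S^4}\langle H_ab,b\rangle+|\delta^ab-2\varphi|^2+|d^a\varphi|^2+2|\varphi|^2 .
\]
By Lemma \ref{lem:S4}, only nonnegative eigenvalues of $\mathcal A$ occur in the expansion of $v$. The coefficient of an eigenfunction is a combination of the two powers $r^{\gamma'-1}$ for which $\gamma'(\gamma'+1)$ is the eigenvalue. Neither $\gamma'$ equals $\gamma$, so the coefficient vanishes.

(ii) Write $v=b(r)+\varphi(r)dr$. Since $\gamma>-\frac12$, we may integrate by parts and obtain
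\[
0=\int_{S^n}|\delta^av|^2+|S^{l-1}|\int_0^{\pi/2}\!\!\int_{S^4}\big(\sin^2r\,|\partial_rb-d^a\varphi|^2+\langle H_ab,b\rangle\big)\cos^{l-1}r\,dr .
\]
Lemma \ref{lem:S4} gives $b=\kappa(r)\omega+d^a\xi(r)$, where $\xi=O(r^\gamma)$. From $\partial_rb=d^a\varphi$ we get $\kappa'=0$ and $\varphi=\partial_r\xi$. So $v-\kappa\omega=d^a\xi$ on $S^n\setminus S_0$. This form is coclosed, and another integration by parts shows that it vanishes.

(iii) Pair the equation with $\omega$. The left side gives zero, because $L_a\omega=0$ and the boundary terms are $O(r^{1+\beta})$. Near $S_0$ we have $i_ZF_a=\cot r\,\omega$. Green's formula gives
\[
\int_{S^n}\langle H_a(i_ZF_a),\omega\rangle=|S^{l-1}|\lim_{r\to0}r^2(\cot r)'\int_{S^4}|\omega|^2\ne0 .
\]
Hence $\tau=0$. By (ii), $v\in\R\omega$, and $v=0$ since $\beta>0$.
\end{proof}

The invariant form $a$ is odd, and \eqref{eq:osc} allows only invariant perturbations of relative size $(\eps/\rho)^{1/2}$. We therefore measure $\so(5)$-valued tensors by
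\[
|\xi|_*=|\xi|+(\eps^{-1}\sin r)^{1/2}|\xi p| .
\]
The vector $\xi p$ determines the odd part of $\xi$. Clearly
\begin{equation}\label{eq:algebra}
|[\xi,\xi']|_*\le C|\xi|_*|\xi'|_* .
\end{equation}
From now on $\eps=\eps_j$ with $j$ large, and all constants are independent of $j$.

\begin{proposition}\label{prop:outer}
Let $\sigma>0$ be small. For every symmetric measurable $1$-form $J$ with $|J|_*\le\sigma\rho^{\beta-3}$ there are $\tau\in\R$ and a symmetric $v\in W^{2,2n}$ such that $\bar A=a_j+v$ and $\psi=\delta^{a_j}v$ satisfy
\begin{equation}\label{eq:outer}
\Y_{\Phi_\tau^*g_0}(\bar A)+d^{\bar A}\psi=J,\qquad|\tau|+\rho|v|_*+\rho^2|\nabla v|_*\le C\sigma .
\end{equation}
Here $\delta^{a_j}$ and $\nabla=\nabla^{a_j}$ refer to $g_0$. For fixed $j$, the pair $(\tau,v)\in\R\times C^1$ depends continuously on $J$ in the weak topology of $L^{2n}$. If $J=0$ on a ball of radius $c\rho$, then $|\nabla^iv|_*\le C(c,i)\sigma\rho^{-1-i}$ on the concentric ball of half the radius.
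\end{proposition}

\begin{proof}
For a weight $\mu$ and $B_q=B_{\rho(q)/10}(q)$, put
\[
\|v\|_{k,\mu}=\sup_{q\in S^n}\sum_{i\le k}\frac{\rho(q)^i}{\mu(q)}\Big(\frac1{|B_q|}\int_{B_q}|\nabla^iv|^{2n}\Big)^{1/2n},
\]
and define $\|v\|^*_{k,\mu}$ in the same way with $|\cdot|_*$. By diffeomorphism invariance,
\[
Y_j:=\partial_\tau|_{\tau=0}\Y_{\Phi_\tau^*g_0}(a_j)=-H_{a_j}(i_ZF_{a_j}).
\]
Near $S_0$, the map $\Phi_\tau$ is an isometry of the quotient $S^n/O(l)$ and changes only the radii of the orbits. For symmetric $A$ we have there
\begin{equation}\label{eq:tau}
\Y_{\Phi_\tau^*g_0}(A)-\Y_{g_0}(A)=i_{X_\tau}F_A,
\end{equation}
with a smooth family of vector fields $X_\tau=O(\tau)$. In particular $|Y_j|_*\le C\rho^{-2}$. We first solve $L_{a_j}v+\tau Y_j=f$ in the symmetric class. Write $v_0=\Pi v$, $v_1=v-v_0$, and likewise $f=f_0+f_1$. We impose
\begin{equation}\label{eq:normal}
\int_{S^n}(1-\eta(r/\eps))\langle v_1,i_ZF_{a_j}\rangle=0 .
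\end{equation}

\emph{Step 1.} We claim that solutions of $L_{a_j}v_1+\tau(1-\Pi)Y_j=f_1$ and \eqref{eq:normal} satisfy
\[
|\tau|+\|v_1\|_{2,\rho^{\beta-1}}\le C\|f_1\|_{0,\rho^{\beta-3}} .
\]
Otherwise, by interior estimates, there are solutions with $j\to\infty$, $|\tau|+\sup\rho^{1-\beta}|v_1|=1$ and $\|f_1\|_{0,\rho^{\beta-3}}\to0$. The limit of $Y_j$ is $-H_a(i_ZF_a)$, which is even and hence annihilated by $\Pi$. By Lemma \ref{lem:cone}(iii), $\tau\to0$ and $v_1\to0$ locally away from $S_0$. So the supremum is attained at points where $\rho\to0$. Rescale by this value of $\rho$ at the nearest point of $S_0$. By $O(l)$-invariance, a subsequence converges to a nonzero form pulled back from $\R^5$. If $\rho/\eps\to\infty$, this contradicts Lemma \ref{lem:cone}(i). If $\rho/\eps$ is bounded, it contradicts Lemma \ref{lem:soliton} and \eqref{eq:normal}. This proves the claim. The problem has index zero, so it is uniquely solvable.

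\emph{Step 2.} Let $\hat v$ be the odd part of $\eta(r/\eps)v_1$. The operator $L_a$ preserves parity. By Step 1 and \eqref{eq:wbound},
\[
\|L_a\hat v\|_{0,\rho^{\beta-7/2}}\le C\eps^{1/2}\|f_1\|^*_{0,\rho^{\beta-3}} .
\]
Moreover $\|\hat v\|_{2,\rho^{\beta-3/2}}\le C\|L_a\hat v\|_{0,\rho^{\beta-7/2}}$. This follows from the argument of Step 1, applied to odd forms with compact support in $S^n\setminus S_0$ and with $\sin r$ in place of $\rho$. The two possible limits vanish by Lemma \ref{lem:cone}(i) and (ii) with $\gamma=\beta-\frac12$, since $\omega$ is even. Hence the estimate of Step 1 also holds in the starred norms.

\emph{Step 3.} Write $v_0=-\phi(r)a$. This form is coclosed, so $L_{a_j}v_0=f_0-\tau\Pi Y_j$ is the inhomogeneous form of \eqref{eq:linode}. Put $\mu_0=(\rho^\beta+\eps/\rho)\rho^{-3}$, and normalize the right side to have norm one in $\|\cdot\|^*_{0,\mu_0}$. For a small fixed $r_1$, the Dirichlet problems on $\{r\le r_1\eps\}$ and $\{r\ge\frac\pi2-r_1\}$ are coercive. Solve them, and continue both solutions to $r_0$ by the ordinary differential equation. After the transformation used in \eqref{eq:osc}, the forcing term on $[r_1\eps,r_0]$ has $L^1(dt)$-norm at most $C\int(\rho^\beta+\eps/\rho)dt\le C$. Both solutions are therefore $O((\eps/\rho)^{1/2})$, together with their $t$-derivatives. By Lemma \ref{lem:ode}, they can be matched at $r_0$, in a unique way, by adding bounded multiples of $\phi_\eps$ and $\tilde\phi_\eps$. Altogether the linear problem has a unique solution, and
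\begin{equation}\label{eq:linouter}
|\tau|+\|v_1\|^*_{2,\rho^{\beta-1}}+\|v_0\|^*_{2,\rho^{-1}}\le C\big(\|f_1\|^*_{0,\rho^{\beta-3}}+\|f_0\|^*_{0,\mu_0}\big).
\end{equation}

\emph{Step 4.} Equation \eqref{eq:outer} differs from the linear problem by a remainder of at least second order in $(\tau,v)$. Suppose that the left side of \eqref{eq:linouter} is at most $\theta\le1$, with $\theta$ small. By \eqref{eq:algebra} and \eqref{eq:tau}, the terms of the remainder which contain $v_1$ or $\tau$ are $O(\theta^2)$ in $\|\cdot\|^*_{0,\rho^{\beta-3}}$. The other terms add up to the invariant form
\[
-\sin^{-2}r\,(9w_j\phi^2+3\phi^3)\,a .
\]
For $r\ge\eps$ we have $|\phi|\le C\theta(\eps/\rho)^{1/2}$, so its $|\cdot|_*$-norm is at most $C\theta^2\eps\rho^{-4}$. For $r\le\eps$ the same bound follows from $\eps|v_0|+\eps^2|\nabla v_0|\le C\theta$. These estimates also show that the remainder has Lipschitz constant $O(\theta)$ between the norms of \eqref{eq:linouter}. The contraction principle gives a unique small solution satisfying \eqref{eq:normal}, and it is $O(\sigma)$.

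Continuity in $J$ follows from uniqueness and the compactness of $W^{2,2n}\subset C^1$. The last assertion is interior regularity at scale $c\rho$. To obtain it for $|\cdot|_*$ where $r\ge\eps$, use a local gauge in which $p$ is constant, and multiply the odd components by the local value of $(\rho/\eps)^{1/2}$. By \eqref{eq:wbound} and \eqref{eq:algebra}, the resulting elliptic system has uniformly bounded coefficients.
\end{proof}

\section{Gluing a bubble along a great sphere}

In this section, we attach a bubble to $\bar A$ along $\Sigma$ and compute the equation for its size.

Let $Q=\operatorname{diag}(1,1,-1,-1,1)$ and $\hat x=x/|x|$. On $\R^4\setminus\{0\}$ define
\[
B_\lambda=\frac{2\lambda^2}{\lambda^2+|x|^2}\,Q(\hat x\wedge d\hat x)Q,\qquad\Xi_\lambda=\partial_\lambda B_\lambda=\frac{4\lambda|x|^2}{(\lambda^2+|x|^2)^2}\,Q(\hat x\wedge d\hat x)Q .
\]
The gauge transformation
\begin{equation}\label{eq:clutch}
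Q(I-2\hat x\hat x^T)(I-2e_5e_5^T)Q
\end{equation}
takes $B_\lambda$ to the smooth form $2(\lambda^2+|x|^2)^{-1}Q(x\wedge dx)Q$. We use it as a transition function, and regard $B_\lambda$ as a smooth connection over $\R^4$. The connection $QB_\lambda Q$ is $O(4)$-equivariantly isomorphic to a stereographic pullback of $a$. For the bubble, even and odd refer to $\so(5)=\so(4)\oplus(\R^4\wedge e_5)$.

For $\operatorname{diag}(k,1)\in K$ we have $Q\operatorname{diag}(k,1)Q=\operatorname{diag}(\pm k,1)$, with the minus sign exactly when $k$ exchanges the two planes. So $B_\lambda$ is $K$-invariant. Let $(\cdot,\cdot)$ be the Euclidean $L^2$-product on $\R^4$. The form $\Xi_\lambda=-\lambda^{-1}i_xF_{B_\lambda}$ is coclosed, is annihilated by $H_{B_\lambda}$, and corresponds to a multiple of $\omega$. The number $(\Xi_\lambda,\Xi_\lambda)$ is independent of $\lambda$.

The next proof adapts the Fourier argument of \cite[Section 3]{Brendle}.

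\begin{lemma}\label{lem:bubble}
Let $\alpha$ be a $K$-invariant $1$-form on $\R^4\times\R^l$ with $|\alpha|\le C(1+|x|)^{-1}$, and let $\nu\in L^\infty(\R^l)$. If $L_{B_1}\alpha=\nu\Xi_1$ and $(\alpha,(1-\eta(|x|))\Xi_1)=0$ on every fibre, then $\alpha=0$ and $\nu=0$.
\end{lemma}

\begin{proof}
Drop the index $1$, and write $L_B=L'-\Delta_{\R^l}$. If $b$ is a $K$-invariant form on $\R^4$, then the even part of $QbQ$ is $K$-invariant, while its odd part changes sign under the exchange of the planes. Transferred to $S^4$, the odd part is thus orthogonal to $a$. The Hessian is conformally invariant, so Lemma \ref{lem:S4} applies to $b$. On the components along $\R^l$ we have $L'=\nabla^*\nabla$. Therefore $L'\ge0$ on $K$-invariant forms.

Let $f(x)$ be smooth, compactly supported and $K$-invariant, with $(f,\Xi)=0$. For $\zeta\in\R^l\setminus\{0\}$, the form $(L'+|\zeta|^2)^{-1}f$ is orthogonal to $\Xi$, and it decays exponentially in $x$ together with its $\zeta$-derivatives. Let $\varphi$ have Fourier transform in $C_c^\infty(\R^l\setminus\{0\})$. By Fourier inversion, $\varphi f=L_Bv$ for a rapidly decreasing $v$ that is orthogonal to $\Xi$ on each fibre. Hence $\int\varphi\,(\alpha,f)=0$. The bounded function $(\alpha,f)$ on $\R^l$ has Fourier support in $\{0\}$, so it is constant. Together with the orthogonality condition, this shows that $\alpha$, and hence $\nu$, is constant along $\R^l$.

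Interior estimates give $|\nabla\alpha|=O(|x|^{-2})$. Pairing the equation with $\Xi$ now gives $\nu=0$. Then $-\Delta|\alpha|\le C|x|^{-4}|\alpha|$, and comparison with $C|x|^{-3/2}+t|x|^{-1/2}$, $t\downarrow0$, gives $|\alpha|=O(|x|^{-3/2})$. So we may integrate by parts, and $\alpha$ defines a $W^{1,2}$ form on $S^4$. The components along $\R^l$ vanish, $\delta^B\alpha=0$, and Lemma \ref{lem:S4} gives $\alpha=\kappa\Xi+d^B\xi$ with $\xi$ invariant under $K$. The section $\xi$ is harmonic. Since $d^B\xi=O(|x|^{-3/2})$, it has a limit at infinity, which lies in $\so(5)^K=0$. The maximum principle gives $\xi=0$, and the orthogonality condition gives $\kappa=0$.
\end{proof}

After a rotation, $U$ contains the north pole $z=\pi/2$ of $\Sigma$. Fix a nonzero smooth function $\chi=\chi(z)$ on $\Sigma$ with $0\le\chi\le1$ and $\spt\chi\subset U\cap\{z>1\}$. Let $\Delta$ be the Laplacian of $\Sigma$, and put
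\[
k=\frac{1-w_j(|z|)^2}{\sin^2z}.
\]
Along $\Sigma$ we have $F_{a_j}(\partial_{x_i},\partial_{x_{i'}})=k\,e_i\wedge e_{i'}$. By Lemma \ref{lem:ode} and the convergence to $W$, we have $C^{-1}\le\rho^2k\le C$.

\begin{lemma}\label{lem:size}
There are $\vartheta_0>0$ and $C_1$ with the following property. For large $j$ and every measurable $\vartheta(z)$ with $|\vartheta|\le\vartheta_0$, the equation
\begin{equation}\label{eq:size}
-\Delta\ell+(k-l+\vartheta\rho^{-2})\ell=\chi
\end{equation}
has a unique $O(l)$-invariant solution on $\Sigma$, and
\begin{equation}\label{eq:adm}
\begin{gathered}
0\le\ell\le C_1\rho^{3/2},\qquad\rho|\nabla\ell|+\rho^2|\nabla^2\ell|\le C_1\ell,\\
\ell\ge C_1^{-1}\text{ on }\spt\chi,\qquad\ell\le C_1\eps^{3/2}\text{ on }\{z\le0\}.
\end{gathered}
\end{equation}
\end{lemma}

\begin{proof}
Let $V=k-l+\vartheta\rho^{-2}$. Let $\varphi$ be the solution of $\Delta\varphi=V\varphi$ which is regular and equal to $1$ at the south pole. Consider first the limiting potential $V=\sin^{-2}z-l$ on $z<0$. Since $\Delta\sin z=-l\sin z$, the quotient $f=\varphi/|\sin z|$ satisfies
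\[
\sin^2z\cos^{l-1}z\,f'(z)=\int_{-\pi/2}^zf(t)\cos^{l-1}t\,dt .
\]
Thus $f$ increases and $f\ge(C|z|)^{-1}$. The integral then diverges as $z\uparrow0$, so $\varphi\to\infty$. Hence $\varphi'(-z_1)>0$ for some arbitrarily small $z_1>0$, which we fix. For large $j$ and small $\vartheta_0$, the actual solution is $C^1$-close to this one on $[-\pi/2,-z_1]$.

On $[-z_1,z_1]$ we may assume that $C^{-1}\le\rho^2V\le C$, and that $z^2V\ge\frac9{10}$ for $|z|\ge\Lambda\eps$, with $\Lambda$ fixed. The function $P=\varphi'/\varphi$ satisfies
\[
P'=V-P^2+(l-1)P\tan z .
\]
Small and large multiples of $1/\rho$ are barriers, so $C^{-1}\le\rho P\le C$ on $[-z_1,z_1]$. For $z\ge\Lambda\eps$, as long as $zP\le\frac32$ we have $z(zP)'\ge zP-(zP)^2+\frac9{10}\ge\frac3{20}$. Hence $zP\ge\frac32$ on $[e^{10}\Lambda\eps,z_1]$. It follows that
\[
\varphi(z)\le C\varphi(z_1)\max(z,\eps)^{3/2}\qquad(z\le z_1).
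\]

A solution of \eqref{eq:size} is a multiple of $\varphi$ on $z\le z_1$. So it remains to solve \eqref{eq:size} on the cap $z\ge z_1$, with the Robin condition $\ell'(z_1)=P(z_1)\ell(z_1)$. There $\sin z$ is a positive strict supersolution, since $k+\vartheta\rho^{-2}\ge C^{-1}$ and $P(z_1)>\cot z_1$. Thus there is a unique solution, and $0\le\ell\le C$. Comparison with the problem in which $V$ and $P(z_1)$ are replaced by their upper bounds gives $\ell\ge C^{-1}$ on the cap. The bounds on the derivatives follow from those on $P$ and from the equation.
\end{proof}

We can now define the metric. For $h\in C_c^\infty((0,\infty),[0,1])$ set
\[
I_0=\frac{(|x|^{-1}\Xi_1,\Xi_1)}{(\Xi_1,\Xi_1)},\qquad I(t)=\frac{(h(t|x|)|x|^{-1}\Xi_1,\Xi_1)}{(|x|^{-1}\Xi_1,\Xi_1)} .
\]
Fix $h$ equal to $1$ on so large an interval that
\begin{equation}\label{eq:h}
|I(t)-1|\le\vartheta_0/(4C_1)\quad\text{for }C_1^{-1}\le t\le2C_1 .
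\end{equation}
For small $\sigma>0$ define
\begin{equation}\label{eq:metric}
g=\Omega^2|dx|^2+N^2g_\Sigma,\qquad N=N_0\exp\Big(\frac{\sigma^2\chi}{lI_0}\int_{|x|/\sigma}^\infty h(t)\,dt\Big).
\end{equation}
This smooth metric does not depend on $j$. It equals $g_0$ outside $\spt\chi\times\{|x|\le C\sigma\}\subset U$, and
\[
\|g-g_0\|_{C^1}\le C\sigma,\qquad\|g\|_{C^2}\le C .
\]

We work in the tube $\mathcal T=\{|x|<c\rho\}$, with $c$ small. In the tube, $\rho$ is evaluated at the foot point $(0,q)$, which changes it by a bounded factor. We call $(\lambda,J)$ admissible if both are symmetric, $\ell=\lambda/\sigma\in W^{2,\infty}(\Sigma)$ satisfies \eqref{eq:adm}, and
\[
|J|_*\le\sigma\rho^{\beta-3},\qquad\spt J\subset\{c\rho/4\le|x|\le c\rho/2\}.
\]
Then $\lambda>0$. Let $\tau,\bar A,\psi$ be given by Proposition \ref{prop:outer}, and put $g_\tau=\Phi_\tau^*g$. On $\mathcal T$ this metric has the form \eqref{eq:metric}, with $\Phi_\tau^*g_\Sigma$ in place of $g_\Sigma$. Let $\Delta_\tau$ be the Laplacian of $\Phi_\tau^*g_\Sigma$. We write
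\[
B=B_{\lambda(q)},\qquad\Xi=\Xi_{\lambda(q)},\qquad\eta_\lambda=\eta(|x|/\lambda),\qquad s=\lambda+|x|,\qquad m=\lambda/\rho\le C_1\sigma\rho^{1/2}.
\]
The operators $L_B$ and $\delta^B$ refer to $g_\tau$. We choose $c$ first and then $\sigma$, both independently of $j$. Constants written $C$ do not depend on $c$ or $\sigma$.

We put $\bar A$ in a gauge adapted to $\Sigma$. First apply the gauge transformation
\[
\exp\Big(\eta\big(|\sin z|/\eps\big)\arctan\Big(\frac{\Omega|x|}{N_0\sin z}\Big)\hat x\wedge e_5\Big).
\]
It is smooth, its $i$-th derivatives are $O(\rho^{-i})$, and it maps $e_5$ to $\pm p$ where $|\sin z|\ge2\eps$. In the new gauge $|\xi|_*$ is uniformly equivalent to $|\xi|+(\rho/\eps)^{1/2}|\xi e_5|$, which we take as its definition on $\mathcal T$. By \eqref{eq:wbound}, $|\partial^ia_j|_*\le C_i\rho^{-1-i}$ in this gauge. By \eqref{eq:K}, the value of $\bar A$ at $x=0$ is $\kappa(z)\,dx\wedge e_5$. Since $J=0$ near $\Sigma$, Proposition \ref{prop:outer} gives $|\nabla^i\kappa|\le C(\eps/\rho)^{1/2}\rho^{-1-i}$ for $i\le3$, once $\sigma$ is small in terms of $c$. Now apply $\exp(-\kappa\,x\wedge e_5)$, which preserves $|\cdot|_*$ up to a bounded factor. Then $\bar A=0$ at $x=0$, and
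\begin{equation}\label{eq:gauge}
|\bar A|_*\le C|x|\rho^{-2},\quad|\partial\bar A|_*\le C\rho^{-2},\quad|\psi|_*\le C\sigma\rho^{-2}\ \text{ on }\mathcal T,\qquad|\partial^2\bar A|_*\le C\rho^{-3}\ \text{ for }|x|\le c\rho/8 .
\end{equation}
For forms with values in the adjoint bundle of $B$, set
\[
\|\alpha\|=\sup_{\mathcal T}m^{-2}\big(s|\alpha|_*+s^2|\nabla^B\alpha|_*\big),\qquad\|f\|'=\sup_{\mathcal T}m^{-2}s^3|f|_* .
\]
We impose the conditions
\begin{equation}\label{eq:side}
\alpha=0\ \text{ on }\partial\mathcal T,\qquad(\alpha,(1-\eta_\lambda)\Xi)=0\ \text{ on every fibre.}
\end{equation}

\begin{lemma}\label{lem:tube}
Let $c$ be small, and let $\sigma$ be small in terms of $c$. For every symmetric $f$ with $\|f\|'<\infty$ there are unique symmetric $\alpha\in W^{2,2n}(\mathcal T)$ and $\nu\in L^\infty(\Sigma)$ satisfying \eqref{eq:side} and $L_B\alpha=f+\nu N^{-2}\Xi$. Moreover,
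\[
\|\alpha\|+\sup\lambda m^{-2}|\nu|\le C\|f\|'.
\]
\end{lemma}

\begin{proof}
Put $\Xi'=(1-\eta_\lambda)\Xi$. Integration by parts in $x$ and the product rule along $\Sigma$ give, for any $\alpha$,
\[
(N^2L_B\alpha,\Xi')=(1-\Delta_\tau)(\alpha,\Xi')+\mathcal M\alpha .
\]
Here $\mathcal M\alpha$ is the fibre integral of a first order expression in $\alpha$, and $|\mathcal M\alpha|\le C\sup_{|x|\le2\lambda}(|\alpha|+\lambda|\nabla^B\alpha|)$. As $1-\Delta_\tau$ is invertible, a solution of the equation satisfies the orthogonality condition if and only if
\begin{equation}\label{eq:nu}
(\Xi,\Xi')\,\nu=\mathcal M\alpha-(N^2f,\Xi').
\end{equation}
Note that $(\Xi,\Xi')$ is a positive constant. Substituting \eqref{eq:nu} gives a compact perturbation of the Dirichlet problem for $L_B$, which has index zero. So it suffices to prove the estimate.

Since $L_B$ preserves parity, we may treat the even and odd parts separately, using the ordinary norm $|\cdot|$ and the weights $\mu=m^2$ and $\mu=(\eps/\rho)^{1/2}m^2$. Both satisfy $\rho|\nabla\mu|+\rho^2|\nabla^2\mu|\le C\mu$. Hence $-\Delta_{g_\tau}(\mu/|x|)\ge\mu/(2|x|^3)$ when $c$ is small. For a large fixed $\Lambda\ge2$, Kato's inequality gives
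\[
-\Delta_{g_\tau}|\alpha|\le\tfrac14|x|^{-2}|\alpha|+|f|+C\lambda|\nu||x|^{-3}\qquad(\Lambda\lambda\le|x|\le c\rho).
\]
The maximum principle with the barrier $\mu/|x|$, local gradient estimates and \eqref{eq:nu} bound $\mu^{-1}(s|\alpha|+s^2|\nabla^B\alpha|+\lambda|\nu|)$ by a constant times
\[
\sup_{\mathcal T}\mu^{-1}s^3|f|+\sup_{|x|\le\Lambda\lambda}\mu^{-1}\big(\lambda|\alpha|+\lambda^2|\nabla^B\alpha|\big).
\]
If the estimate failed, there would be a sequence with $\sigma/c\to0$ for which the first term tends to $0$ and the second equals $1$. Rescale by $\lambda(q)$ at a fibre $q$ where the second supremum is attained, and divide by $\mu(q)$. Since $m/c\to0$, the tubes exhaust $\R^4\times\R^l$, and $\lambda/\lambda(q)$ and $\mu/\mu(q)$ tend to $1$ locally. A subsequence converges in $C^1_{\rm loc}$ to a nonzero form as in Lemma \ref{lem:bubble}, with weak$^*$ convergence of the multipliers. This is a contradiction.
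\end{proof}

\begin{proposition}\label{prop:inner}
There are $C_2$ and $c$ such that the following holds for small $\sigma$, uniformly for large $j$. For every admissible $(\lambda,J)$ there are unique symmetric $\alpha$ and $\nu$, with $\|\alpha\|\le C_2$ and \eqref{eq:side}, such that $A'=B+\eta_\lambda\bar A+\alpha$ satisfies
\begin{equation}\label{eq:inner}
\Y_{g_\tau}(A')+d^{A'}(\eta_\lambda\psi+\delta^B\alpha)=J+(\nu-\Delta\lambda)N^{-2}\Xi\quad\text{on }\mathcal T .
\end{equation}
Moreover,
\begin{equation}\label{eq:reduced}
\nu=(k-l+\vartheta\rho^{-2})\lambda-\sigma\chi\quad\text{with }|\vartheta|\le\vartheta_0 .
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1: existence.} We have $F_B=F_{B_\lambda}+d\lambda\wedge\Xi$. On each fibre, $B_\lambda$ is Yang-Mills, $i_xF_{B_\lambda}=-\lambda\Xi$, and $\Xi$ is coclosed and has no radial part. Therefore
\[
\Y_{g_\tau}(B)=l\,\frac{\partial_{|x|}\log N}{\Omega^2|x|}\,\lambda\Xi-N^{-2}\Big(\big(\Delta_\tau\lambda+(l-2)\langle\nabla\log N,\nabla\lambda\rangle\big)\Xi+|\nabla\lambda|^2\partial_\lambda\Xi\Big),
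\]
with gradients taken in $\Phi_\tau^*g_\Sigma$. Using \eqref{eq:outer} and $\eta_\lambda J=J$, we write \eqref{eq:inner} as
\[
L_B\alpha+E_1+E_2+E_3+\mathcal N(\alpha)=\nu N^{-2}\Xi,
\]
where $\mathcal N(0)=0$ and
\begin{align*}
E_1&=\Y_{g_\tau}(B)+N^{-2}(\Delta\lambda)\Xi,\\
E_2&=\Y_{g_\tau}(B+\eta_\lambda\bar A)-\Y_{g_\tau}(B)-\eta_\lambda\Y_{g_\tau}(\bar A),\\
E_3&=\eta_\lambda\big(\Y_{g_\tau}(\bar A)-\Y_{\Phi_\tau^*g_0}(\bar A)\big)+d^{B+\eta_\lambda\bar A}(\eta_\lambda\psi)-\eta_\lambda d^{\bar A}\psi .
\end{align*}
Since $|\Xi|\le C\lambda s^{-3}$, $|\partial_\lambda\Xi|\le Cs^{-3}$ and $|\nabla\lambda|\le Cm$, we have $\|E_1\|'\le C$. The form $E_2$ is supported in $|x|\ge\lambda$, where $|B|+s|\partial B|\le C\lambda^2s^{-3}$. Each of its terms contains $\bar A$ or $\partial\bar A$, and either contains $B$ or $\partial B$ or is supported in $|x|\le2\lambda$. So \eqref{eq:gauge} gives $\|E_2\|'\le C$. The first part of $E_3$ is bounded, and it is supported where $g\ne g_0$. There $m^2s^{-3}\ge(C\sigma)^{-1}$. Together with the bound on $\psi$, this gives $\|E_3\|'\le C\sigma$.

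The remainder $\mathcal N(\alpha)$ contains no second derivatives of $\alpha$. Each of its linear terms contains $\bar A$, $\partial\bar A$ or $\psi$, and so gains a factor $s^2/\rho^2\le4c^2$. Each nonlinear term gains a factor $m^2$. On the ball $\|\alpha\|\le C_2$, the Lipschitz constant of $\mathcal N$ is thus at most $Cc^2+C(C_2)\sigma^2$. Choose $C_2$ large, then $c$ small, and then $\sigma$ small. Lemma \ref{lem:tube} and the contraction principle give $\alpha$ and $\nu$.

\emph{Step 2: the limit equation.} Keep $c$ fixed. We claim that
\begin{equation}\label{eq:claim}
\frac{\rho^2}\lambda\Big(\nu-(k-l)\lambda+\sigma\chi I(\lambda/\sigma)\Big)\to0\quad\text{as }\sigma\to0,
\end{equation}
uniformly on $\Sigma$, in $j$, and in the admissible pair. By \eqref{eq:h} and $\rho^2\le2$, this implies \eqref{eq:reduced}.

Take any sequence of such data with $\sigma\to0$, and any points $q\in\Sigma$. Rescale by $\lambda(q)$ at $(0,q)$, and divide the equation by $m(q)^2$. Pass to a subsequence along which all bounded scalar quantities at $q$ converge. Below they denote their limits. Then $\alpha$ converges in $C^1_{\rm loc}$ to some $\alpha_\infty=O((1+|x|)^{-1})$. The terms $E_3$ and $\mathcal N(\alpha)$ tend to zero locally uniformly, and so do all terms of $E_1$, $E_2$ and $\mathcal M\alpha$ that contain $\nabla^2\lambda$. Since
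\[
\partial_{|x|}\log N=-|x|+O(|x|^5)-\frac{\sigma\chi}{lI_0}h(|x|/\sigma),
\]
the term $E_1$ converges locally uniformly to
\[
E_1^\infty=-l\rho^2\,\Xi_1-\frac{\sigma\chi\rho^2}{\lambda}\,\frac{h(\lambda|x|/\sigma)}{I_0|x|}\,\Xi_1-\frac{|\nabla\lambda|^2}{m^2}\,\partial_\lambda\Xi_\lambda|_{\lambda=1}.
\]
By \eqref{eq:gauge}, the rescaled $\bar A/m^2$ converges to a form $G$ whose coefficients are linear in $x$ and constant along $\R^l$. By Proposition \ref{prop:outer}, the limit is unchanged if $\bar A$ is replaced by $a_j$, so $G$ is $O(4)$-invariant. Its even part is therefore a multiple of $x\wedge dx$, and the curvature of $a_j$ along $\Sigma$ shows that it equals $\frac12\rho^2k\,x\wedge dx$. The term $E_2$ converges to $E_2^\infty=H_{B_1}(\eta(|x|)G)$.

By \eqref{eq:nu}, the rescaled multiplier $\rho^2\nu/\lambda$ converges locally uniformly to some $\nu_\infty$, and
\[
L_{B_1}\alpha_\infty+E_1^\infty+E_2^\infty=\nu_\infty\Xi_1 .
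\]
Apply Lemma \ref{lem:bubble} to the difference of $(\alpha_\infty,\nu_\infty)$ and a translate. It shows that both are constant along $\R^l$. Pairing with $\Xi_1$ gives $\nu_\infty(\Xi_1,\Xi_1)=(E_1^\infty+E_2^\infty,\Xi_1)$.

\emph{Step 3: the pairings.} Since $(\Xi_\lambda,\Xi_\lambda)$ is constant, $(\partial_\lambda\Xi_\lambda,\Xi_\lambda)=0$. Thus
\[
\frac{(E_1^\infty,\Xi_1)}{(\Xi_1,\Xi_1)}=-l\rho^2-\frac{\sigma\chi\rho^2}\lambda I(\lambda/\sigma).
\]
Let $\theta=\hat x\wedge d\hat x$ on $S^3$, and $M_0=\int_{S^3}|\theta|^2$. Then
\[
(\Xi_1,\Xi_1)=16M_0\int_0^\infty\frac{t^5\,dt}{(1+t^2)^4}=\frac83M_0 .
\]
Conjugation by $Q$ has trace $-2$ on the six-dimensional space $\so(4)$, so $\int_{S^3}\langle\theta,Q\theta Q\rangle=-M_0/3$. On the sphere $|x|=t$, the even part of $G$ is $\frac12\rho^2k\,t^2\theta$, and $\Xi_1=(4t^{-2}+O(t^{-4}))Q\theta Q$. As $H_{B_1}\Xi_1=0$, Green's formula gives
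\[
(E_2^\infty,\Xi_1)=\lim_{t\to\infty}t\int_{S^3}\big(\langle G,\partial_t\Xi_1\rangle-\langle\partial_tG,\Xi_1\rangle\big)=-8\rho^2k\int_{S^3}\langle\theta,Q\theta Q\rangle=\rho^2k\,(\Xi_1,\Xi_1).
\]
This proves \eqref{eq:claim}.
\end{proof}

The matrix $Q$ was used twice. It removes the unstable direction of the bubble from the symmetric class, and it gives the potential $+k$. With the identity in place of $Q$, the last computation would give $-3k$.

\section{The construction of smooth Yang-Mills connections with a nonstationary limit}

In this section, we match the inner and outer solutions and let $j\to\infty$.

Given an admissible pair, let $\zeta=1-\eta(4|x|/(c\rho))$ and define
\begin{equation}\label{eq:A}
A=\eta_\lambda\bar A+\zeta(B+\alpha),\qquad\Psi=\eta_\lambda\psi+\zeta\,\delta^B\alpha
\end{equation}
on $\mathcal T$, in the gauge of \eqref{eq:gauge}. Extend them by $\bar A$ and $\psi$ outside $\mathcal T$.

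\begin{proposition}\label{prop:fixed}
Let $\sigma$ be sufficiently small. For every large $j$ there is an admissible pair for which $\Y_{g_\tau}(A)=0$.
\end{proposition}

\begin{proof}
By \eqref{eq:outer} and \eqref{eq:inner},
\begin{equation}\label{eq:global}
\Y_{g_\tau}(A)+d^A\Psi=J-\hat J+\zeta(\nu-\Delta\lambda)N^{-2}\Xi\quad\text{on }S^n .
\end{equation}
Here $\hat J$ is supported in $\{c\rho/4\le|x|\le c\rho/2\}$, where it is given by
\begin{gather*}
\hat J=\zeta\,\mathcal G(B+\alpha,\delta^B\alpha)-\mathcal G\big(\zeta(B+\alpha),\zeta\delta^B\alpha\big),\\
\mathcal G(b,\varphi)=\Y_{g_\tau}(\bar A+b)+d^{\bar A+b}(\psi+\varphi)-\Y_{g_\tau}(\bar A)-d^{\bar A}\psi .
\end{gather*}
The second derivatives of $B$, $\alpha$ and $\bar A$ cancel in $\hat J$. So \eqref{eq:gauge} and $\|\alpha\|\le C_2$ give
\[
|\hat J|_*\le C(c)m^2\rho^{-3}\le C(c)\sigma^2\rho^{-2}\le\sigma\rho^{\beta-3}
\]
for small $\sigma$, independently of $j$. Let $\ell$ solve \eqref{eq:size} with the function $\vartheta$ from \eqref{eq:reduced}, and put $\hat\lambda=\sigma\ell$. By Lemma \ref{lem:size}, the pair $(\hat\lambda,\hat J)$ is admissible.

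Fix $j$. Give the set of admissible pairs the $C^1$ topology in $\lambda$ and the weak $L^{2n}$ topology in $J$. This set is nonempty, convex, compact and metrizable, and $\lambda$ has a positive lower bound on it. We check that $(\lambda,J)\mapsto(\hat\lambda,\hat J)$ is continuous. Along a convergent sequence, $\tau$ converges, and $\bar A$ converges in $C^1$ and smoothly near $\Sigma$. The forms $\alpha$ are bounded in $W^{2,2n}$ and the functions $\nu$ in $L^\infty$. Since $\nabla^2\lambda$ enters \eqref{eq:inner} linearly, any weak limit solves the limit problem. By uniqueness, $\alpha$ converges in $C^1$ and $\vartheta$ converges weakly$^*$. Hence $\hat J$ converges, and so does $\hat\lambda$, by the bounds and the uniqueness in Lemma \ref{lem:size}.

The Schauder--Tychonoff theorem gives a fixed point. For it, $J=\hat J$, and \eqref{eq:size} and \eqref{eq:reduced} give $\Delta\lambda=\nu$. So \eqref{eq:global} becomes $\delta^AF_A+d^A\Psi=0$. Finally,
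\[
\int_{S^n}|d^A\Psi|^2=-\int_{S^n}\langle F_A,[F_A,\Psi]\rangle=0 ,
\]
and therefore $\delta^AF_A=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Fix $\sigma$ so small that Proposition \ref{prop:fixed} applies and the metric \eqref{eq:metric} lies in the given neighborhood of $g_0$. For each large $j$ let $A$ and $\tau=\tau_j$ be as in that proposition. Then $(\Phi_{-\tau_j})^*A$ is a Yang-Mills connection for $g$. Pass to a subsequence with $\tau_j\to\tau_\infty=O(\sigma)$, and set
\[
\Gamma_0=\Sigma\cap\{z\le0\},\qquad\Gamma=\Phi_{\tau_\infty}(\Gamma_0)=\Sigma\cap\{z\le\tau_\infty\}.
\]
Since $\Phi_{\tau_j}$ converges smoothly, we may make all estimates for $A$ and $\Gamma_0$.

We first trivialize the bundle. The transition function \eqref{eq:clutch} extends from $\hat x\in S^3$ to $\hat x\in S^4$ by the same formula, so it is null-homotopic in $SO(5)$. Use a fixed null-homotopy, as a function of $x/\lambda$, to change the gauge in $|x|\le\lambda$. Then undo the two gauge transformations that led to \eqref{eq:gauge}. This makes $A$ a Lipschitz connection form on $S^n\times\R^5$, with
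\[
|A|\le C\Big(\frac{\lambda^2}{s^3}+\frac{m^2}s+\frac1\rho\Big),\qquad|\partial A|\le C\Big(\frac{\lambda^2}{s^4}+\frac{m^2}{s^2}+\frac1{\rho^2}\Big).
\]
The first two terms in each bound occur only in $\mathcal T$. On each fibre they contribute at most $C(1+m^4|\log m|)\le C$ to the integral of $|A|^4+|\partial A|^2$. Since $S_0$ has codimension five, we obtain
\begin{equation}\label{eq:morrey}
\int_{\{r\le t\}}\big(|A|^4+|\partial A|^2\big)\le Ct\qquad(0<t\le\pi/2).
\end{equation}

A weak Yang-Mills connection of class $W^{1,2n}$ on a closed manifold becomes smooth after a $W^{2,2n}$ gauge transformation \cite[Chapter 9]{Wehrheim}. Composing with a smooth approximation of its inverse, we may take this transformation arbitrarily close to the identity. We thus obtain smooth Yang-Mills connections $A_j$ for $g$, whose distance from $(\Phi_{-\tau_j})^*A$ in $W^{1,2n}$ tends to zero. By \eqref{eq:morrey}, they are bounded in $W^{1,2}\cap L^4$. A subsequence converges to some $A_\infty$, weakly in $W^{1,2}$ and strongly in $L^2$. It follows that $F_{A_j}\rightharpoonup F_{A_\infty}$ in $L^2$ and that $A_\infty$ is a weak Yang-Mills connection.

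By \eqref{eq:adm}, $\lambda$ is bounded below on compact subsets of $\{z>0\}$, uniformly in $j$. So $A$ and $F_A$ are uniformly bounded on compact subsets of $S^n\setminus\Gamma_0$. Interior estimates for the Yang-Mills equation then bound $\nabla^AF_A$ there. Hence $F_{A_j}\to F_{A_\infty}$ locally uniformly outside $\Gamma$.

On compact subsets of $\{z<0\}$, we have $\lambda\le C\eps^{3/2}\to0$ and $m\to0$. So the limit satisfies $|A|+|\partial A|\le C$ near such a set. Thus $A_\infty$ is locally Lipschitz outside $\partial\Gamma$, and smooth there up to gauge. In the part $|x|\le t$ of the tube over such a set, \eqref{eq:A} gives
\[
|F_A-F_{B_\lambda}|\le C\big(m|\Xi|+m^2s^{-2}+1\big),\qquad\int|F_A-F_{B_\lambda}|^2\le Ct^4+o(1),
\]
where $F_{B_\lambda}$ is the curvature along the fibres. Its energy on each fibre tends to $32\pi^2$ and concentrates at $x=0$. Its stress tensor is $|F_{B_\lambda}|^2$ times the projection onto $T\Sigma$, because the $\R^4$-block is trace-free and is a multiple of the identity. By \eqref{eq:morrey}, no energy concentrates on $S_0$. This proves the formula for the limit of the energy measures, and it shows that
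\[
T_{A_j}dV_g\rightharpoonup T_{A_\infty}dV_g+32\pi^2\,\operatorname{proj}_{T\Sigma}\,\mathcal H^{n-4}\lfloor\Gamma .
\]
Each $A_j$ is smooth and hence stationary. Passing to the limit,
\[
\int_{S^n}\langle T_{A_\infty},DX\rangle dV_g=-32\pi^2\int_\Gamma\operatorname{div}_\Sigma X\,d\mathcal H^{n-4}.
\]
Near $\Gamma$ the metric is round and $\Sigma$ is totally geodesic. The divergence theorem now gives \eqref{eq:force}.
\end{proof}

\end{document}
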